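# From Canards to Structural Stability in the Forced van der Pol Equation of Cartwright and Littlewood

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the van der Pol equation with large damping $k$ and large sinusoidal forcing, the setting in which Cartwright and Littlewood discovered chaotic solutions. We determine the global dynamics for all forcing amplitudes outside a set of measure at most $e^{-ck}$. For these amplitudes, the period map satisfies Axiom A and strong transversality, and so it is structurally stable. It has exactly one or two stable subharmonics, and almost every solution converges to one of them. We compute the limiting proportion of amplitudes with two stable subharmonics, and we identify the horseshoe that accompanies them. Then, we show that the exponential bound has the right order: strange attractors with SRB measures occur for a set of amplitudes of measure at least $e^{-Ck}$. Structural stability in this regime was previously known for Levi's modification of the equation, outside a family of gaps. Our results concern the original equation and cover all but an exponentially small part of the gaps. The proofs rest on a formula for the first variation along an arbitrary canard and a convexity identity for the second variation. They use no computer assistance.

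**Keywords** forced van der Pol equation, canards, subharmonics, horseshoes, structural stability, strange attractors

**AMS subject classifications** 34E17, 34C26, 37C20, 37D20, 37D45

## 1 Introduction

The periodically forced van der Pol oscillator is the equation in which chaotic solutions of a dissipative system were first found, and the one that led Smale to the horseshoe [CL45, Le49, Sm67]. In the form studied by Cartwright and Littlewood, it reads
$$\ddot x+k(x^2-1)\dot x+x=kb\lambda\sin\lambda t,\qquad k\gg1. \tag{1.1}$$
With $f(x)=\frac13x^3-x$, this is equivalent to
$$\dot x=k\big(y-b\cos\lambda t-f(x)\big),\qquad \dot y=-x/k. \tag{1.2}$$
We write $T=2\pi/\lambda$, and we let $P$ be the period map from $t=-T/2$ to $t=T/2$. For $b>\frac23$, a single harmonic attracts every solution [CL45, Ll72]. The range of interest is $0<b<\frac23$.

Cartwright and Littlewood [CL45] announced a description of this range, and Littlewood [Li57] supplied the proofs. Outside certain excluded intervals of $b$, there are stable subharmonics of one odd order or of two consecutive odd orders. In the second case there are also infinitely many other periodic solutions and uncountably many non-periodic ones. This work predates the notion of a hyperbolic set. Levinson [Le49] treated a piecewise linear model. Levi [Lv81] proved hyperbolicity and structural stability for a modified equation, with nearly piecewise constant damping and forcing, when $b$ lies outside a family of small gaps. For (1.1) itself, the corresponding one-dimensional map was derived by formal asymptotics [GVW76, GNV84].

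Later work has been organized around canards, which are solutions that follow a repelling branch of the critical manifold. Burke, Desroches, Granados, Kaper, Krupa and Vo [BDG16] distinguish forcing frequencies of order $\varepsilon$, $\sqrt\varepsilon$ and $1$ on the fast time scale, where $\varepsilon=k^{-2}$. They locate the maximal canards for weak forcing in each regime. The global dynamics organized by canards has been studied mainly at low frequency [GHW03, BEG03]. There, Haiduc [Ha09] proved structural stability with a horseshoe for particular parameters, and strange attractors were studied in a variant of the equation [GWY06]. Equation (1.1) has fast-time frequency $\lambda\sqrt\varepsilon$, so it lies in the intermediate regime and is not covered by those results.

Two questions about (1.1) have therefore remained open, as far as we know. Is the equation itself hyperbolic and structurally stable? And what happens in the excluded intervals? This article addresses both.

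A *subharmonic of order $n$* is a solution of least period $nT$. It is *symmetric* if $x(t+nT/2)=-x(t)$. Solutions that differ by a time shift in $T\mathbb Z$ are counted as one. The map $P$ has an absorbing disc, and its restriction to this disc extends to a diffeomorphism of the sphere whose only additional recurrence is a source at infinity. We call $P$ *globally hyperbolic* if this extension satisfies Axiom A and strong transversality. By Robbin's theorem [Ro71], it is then $C^1$ structurally stable.

Put
$$q(t)=b(1-\cos\lambda t),\qquad g(x)=f(x)+\tfrac23=\tfrac13(x-1)^2(x+2),\qquad y_c=\tfrac23-b .$$
Let $x_+(s)\ge1$ solve $g(x)=s$, and define
$$M(m)=\int_0^T x_+\big(m+q(t)\big)\,dt,\qquad \kappa(b)=\frac{M(0)}{M(2y_c)},\qquad \mathcal N(b)=\int_0^{2y_c}\frac{dm}{M(m)} .$$
Since $M$ increases with $m$ and with $b$, we have $0<\kappa<1$ and $\beta:=-\mathcal N'(b)>0$. Throughout, $\lambda>0$ and a compact interval $\mathcal B\subset(0,\frac23)$ of positive length are fixed. Our principal result is the following.

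**Theorem 1.1 (hyperbolicity).** *There are $c,k_0>0$ such that for each $k>k_0$ there is a set $E_k\subset\mathcal B$, of Lebesgue measure at most $e^{-ck}$, with the following properties for all $b\in\mathcal B\setminus E_k$.*

1. *$P$ is globally hyperbolic.*
2. *Equation (1.1) has exactly one or two stable periodic solutions. They are symmetric subharmonics of odd order $(2+o(1))k\mathcal N(b)$. If there are two, their orders differ by $2$.*
3. *Lebesgue almost every solution converges to one of them.*

The second result identifies the dynamics away from the transitions.

**Theorem 1.2 (alternation of simple and chaotic dynamics).** *There are smooth functions $\alpha_k:\mathcal B\to\mathbb R$ with $\alpha_k'=k(\beta+o(1))$ such that the following holds for each $\epsilon_1>0$ and all large $k$. Here $\{\alpha_k\}$ is the fractional part.*

1. *If $\kappa+\epsilon_1\le\{\alpha_k\}\le1-\epsilon_1$, then $P$ is globally hyperbolic. Its nonwandering set consists of a repelling fixed point, one stable periodic orbit and one saddle orbit.*
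2. *If $\epsilon_1\le\{\alpha_k\}\le\kappa-\epsilon_1$, then $P$ is globally hyperbolic. Its nonwandering set consists of a repelling fixed point, two stable periodic orbits and a Cantor set. On the Cantor set, the half-cycle map of Section 4 is conjugate to the edge shift with matrix $\left(\begin{smallmatrix}2&1\\1&0\end{smallmatrix}\right)$.*

*In particular, the measure of the set of $b\in\mathcal B$ with two stable subharmonics tends to $\int_{\mathcal B}\kappa(b)\,db$.*

This is Levi's picture for the original equation. Theorem 1.1 goes further, since it also covers the transitions. The third result shows that its exceptional set cannot be made smaller than exponential.

**Theorem 1.3 (strange attractors).** *There is $C>0$ such that, for large $k$, the map $P$ has a physical SRB measure with a positive Lyapunov exponent for a set of $b\in\mathcal B$ of measure at least $e^{-Ck}$. Hence $e^{-Ck}\le|E_k|\le e^{-ck}$.*

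We borrow from [Lv81] the reduction to an annulus map and the model of a circle map with one steep arc. The new ingredients are two estimates along canards. The first expresses the derivative of the circle map through one positive double integral, uniformly over canards of all lengths. The second shows that the circle map is strictly convex on one side of the maximal canard and strictly concave on the other, wherever its slope is in transition.

The article proceeds as follows. Section 2 classifies the passages near a fold, and Section 3 proves the two estimates. Section 4 constructs the circle map. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.3 in Section 6. Appendix A shows that the reduction accounts for every solution but one.

The letters $c,C$ denote positive constants independent of $k$ and $b$, and $o(1)$ refers to $k\to\infty$, uniformly in $b$. A quantity is *negligible* if it is $O(e^{-ck^2})$.

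## 2 Large-Amplitude Forcing: Dips, Jumps and Canards

In this section, we describe how a solution leaves the upper attracting branch.

### 2.1 The Layer Problem

Set $\delta=1/k$, $m=y+y_c$, $\mu=km$ and $B=kb$. Then $kq=B(1-\cos\lambda t)$, and (1.2) becomes
$$\dot x=\mu+k\big(q(t)-g(x)\big),\qquad\dot\mu=-x. \tag{2.1}$$
By Appendix A, it suffices to consider solutions with $|x|\le4$ and $|y|\le10$.

For frozen $s=m+q\in[0,\frac43]$, the equilibria of the $x$-equation are the roots $x_-(s)\le-1\le x_0(s)\le1\le x_+(s)$ of $g=s$. We set $x_0=1$ for $s<0$ and $x_0=-1$ for $s>\frac43$. Two facts follow from the sign and size of $\dot x$.

- **(F1)** While $m+q\ge c$, a solution in $x\ge1$ is within $o(1)$ of $x_+(m+q)$ after a time $o(1)$. The same holds for $x\le-1$ and $x_-$ while $m+q\le\frac43-c$.
- **(F2)** While $m+q\le\frac43-c$, a solution lying a fixed distance below $x_0(m+q)$ reaches $x\le-1$ in time $O(\delta)$.

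The function $x_0(\frac23+\cdot)$ is odd and nonincreasing, strictly so on $[-\frac23,\frac23]$. Also $m+q=\frac23+y-b\cos\lambda t$. Hence
$$\int_0^Tx_0(m+q)\,dt>0\quad\text{for each fixed }y<0. \tag{2.2}$$
We introduce the positive numbers
$$\ell=\int_0^Tx_+(q)\,dt=M(0),\qquad\ell_0=\int_0^Tx_0(q)\,dt,\qquad\ell_-=-\int_0^Tx_-(q)\,dt=M(2y_c).$$
The last equality uses $x_-(s)=-x_+(\frac43-s)$. Thus $\kappa=\ell/\ell_-$.

If $(x,y)(t)$ solves (1.2), then so does $-(x,y)(t+T/2)$. Therefore $P=Q^2$, where $Q$ is the flow from $-T/2$ to $0$ followed by the reflection
$$(x,\mu)\mapsto\big(-x,\ \tfrac43k-2B-\mu\big). \tag{2.3}$$

### 2.2 Passage Near the Fold

When $\mu=O(1)$, the branches $x_+$ and $x_0$ meet at the *grazing times* $jT$. Fix $\mu_1>1$ and an integer $n_0\ge(\mu_1+\lambda)/T+5$. We call $J=[t_0,t_1]=[-T/2,n_0T]$ the *window*. Until the end of Section 3, we consider solutions on $J$ with $1\le x(t_0)\le4$ and $1\le\mu(t_0)\le\mu_1$. For these, $\mu=O(1)$ on $J$.

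Fix $C_1\geq1$ so that $\mu+kq>0$ outside the intervals $I_j=\{|t-jT|\le C_1\sqrt\delta\}$. The line $x=1$ can then be crossed downwards only during some $I_j$. Moreover, $\dot x\le-ck$ in a fixed band $|x+1|\le c_0\le\frac12$. So a solution that reaches $x=-1$ has $f'(x)\ge c$ from a time $O(\delta)$ later until $t_1$.

For an interval $I$, define
$$K(s,t)=\exp\Big(-k\int_s^tf'(x)\Big),\qquad\mathcal K(I)=\iint_{s<t\text{ in }I}K,\qquad\mathcal K^*(I)=\iint_{s<t\text{ in }I}K^{-1}.$$
We write $\mathcal K=\mathcal K(J)$, $L(t)=\int_{t_0}^tK(s,t)\,ds$ and $R(s)=\int_s^{t_1}K(s,t)\,dt$. Then
$$\int_JL=\int_JR=\mathcal K,\qquad L(t)R(t)\le\mathcal K,\qquad L,R\ge c\delta\ \text{ on }[t_0+\delta,t_1-\delta]. \tag{2.4}$$

**Lemma 2.1.** *For $s<t$ in $J$, we have $k\int_s^t|f'(x)|\ge ck(t-s)^2-C$.*

**Proof.** We may assume that $l=t-s\le T$ and that $kl^2$ is large. On some subinterval of length $l/4$, the distance to $T\mathbb Z$ is at least $l/8$, so $q\ge c_1l^2$. On this subinterval and for small $c_2$, we have $\dot x\ge\frac12kc_1l^2$ in the band $|x-1|\le c_2l$, and $\dot x\le-ck$ in the band $|x+1|\le c_2l$. The solution spends at most $l/8$ in the two bands together. Outside them, $|f'|\ge c_2l$. ∎

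Call an interval *damped* if $k\int\max(-f',0)=O(1)$ over it. On a damped interval, Lemma 2.1 gives
$$K(s,t)\le Ce^{-ck(t-s)^2}, \tag{2.5}$$
so that the integral of $K$ in either variable is $O(\sqrt\delta)$. The same holds for $K^{-1}$ on an interval where $|x|\le1$.

Let $\gamma=\lambda\sqrt{b/2}$. The outcome of the $j$th grazing depends on $\nu_j=\mu(jT)+\gamma$. In the next lemma, we shift that grazing to $t=0$ and write $\nu=\nu_j$.

**Lemma 2.2.** *Let $\sigma>0$ be small and fixed. The following hold with constants depending on $\sigma$.*

**(a) Jump.** *If $\nu\le-\sigma$, then $x\le-\frac32$ at some time $t\le C\sqrt\delta$. If also $x(s')=1$ for some $s'\ge-C_1\sqrt\delta$, and $[s,s']$ is damped, then $\mathcal K([s,t_1])=O(\sqrt\delta)$.*

**(b) Dip.** *If $\nu\ge\sigma$ and $x(-T/2)\ge1$, then $[-T/2,T/2]$ is damped, and $x\ge1$ for $C\sqrt\delta\le|t|\le T/2$.*

**(c) Canard.** *If $|\nu|\le\sigma$ and $x(-T/2)\ge1$, then $x=1+O(\sqrt\delta)$ and $-2\gamma\le\dot x\le-\gamma/2$ on $I_0$, and $x$ crosses $1$ there.*

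**Proof.** Let $\chi=x_+(q)$ for $t\le0$ and $\chi=x_0(q)$ for $t\ge0$. This is the singular canard. It solves $(\chi-1)\sqrt{(\chi+2)/3}=-\sqrt{2b}\sin(\lambda t/2)$, so it is analytic and $\dot\chi(0)=-\gamma$. The difference $z=x-\chi$ satisfies
$$\dot z=\mu-\dot\chi-k\big(g(x)-g(\chi)\big),\qquad g(x)-g(\chi)=f'(\chi)z+\tfrac13(2\chi+x)z^2 .$$
Choose a small $t_\sigma>0$ such that $|\mu-\dot\chi-\nu|\le\sigma/2$ for $|t|\le t_\sigma$. We work in this interval.

(a) For $t\le0$ and $z\ge0$, we have $\dot z\le-\sigma/2-kz^2$. Hence $z(0)\le0$. For $t\ge0$ and $-\frac32\le x\le\chi$, we have $\dot z\le-\sigma/2-kz^2/7$. So the first time $t_*$ with $x=-\frac32$ satisfies $t_*\le C\sqrt\delta$.

On $[s',t_*]$, put $V=1+kg(x)$. There $\dot x=-V+O(1)$ and $|f'|\le C\sqrt g$, so
$$\frac d{dt}\log\frac V{K(s',t)}=\frac{kf'(x)(\dot x+V)}V=O(\sqrt k).$$
The interval has length $O(\sqrt\delta)$, so $K(s',t)$ is comparable to $V\ge1$. We have $\int_{s'}^{t_*}V=O(1)$. After $t_*$, the kernel decays from $O(k)$ at rate $ck$. Thus $R=O(1)$ on $[s',t_*]$. Together with (2.5) on $[s,s']$ and on $[t_*,t_1]$, this gives the claim.

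(b) We have $x\ge1$ until $I_0$, and the attraction of $\chi$ gives $z(-t_\sigma)=O(\delta)$. While $1\le x\le\chi$, we have $\dot z\ge\sigma/2$. Since also $\dot z>0$ whenever $z=0$, it follows that $z>0$ on $[-t_\sigma/2,t_\sigma]$. For $t\ge C_1\sqrt\delta$ and as long as $x\le1$, we have
$$\dot z\ge\sigma/2+\tfrac12k(1-\chi)z\ge\sigma/2+c\sqrt k\,z,\qquad z\le1-\chi\le Ct .$$
These are compatible only for $t\le C\sqrt\delta$. So any dip below $x=1$ has duration and depth $O(\sqrt\delta)$.

(c) Again $z(-t_\sigma)=O(\delta)$, and now $|\mu-\dot\chi|\le2\sigma$. The constants in the rest of this proof do not depend on $\sigma$. For $t\le-\sqrt\delta$ we have $f'(\chi)\ge c\sqrt\delta$, so a strip $|z|\le C\sigma\sqrt\delta$ is forward invariant. Gronwall's inequality extends this bound over $I_0$. Hence $\dot x=-\gamma+O(\sigma)$ there. ∎

### 2.3 Regular and Critical Solutions

Fix $\sigma<\ell_0/3$ as in Lemma 2.2. Let $n$ be the first index with $\nu_n<\sigma$. By (b) and (F1),
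$$\nu_j=\mu(t_0)+\gamma-(j+\tfrac12)\ell+o(1),\qquad j\le n. \tag{2.6}$$

If $\nu_n\le-\sigma$, we call the solution *regular*. By (a), it has $\mathcal K=O(\sqrt\delta)$.

Otherwise we call it *critical*. By (c), it enters $|x|<1$ at a time $t_-\in I_n$. Let $t_+$ be the next time with $|x|=1$, and let $d=t_+-t_-$ be the duration of the canard. The solution is *falling* if $x(t_+)=-1$, and *rising* if $x(t_+)=1$.

If a critical solution has not reached $x=-1$ before $I_{n+1}$, then (F2) gives $\nu_{n+1}\le\sigma-\ell_0+o(1)<-\sigma$, so (a) applies at that grazing. In particular, every solution has $f'(x)\ge c$ during the last two periods of $J$.

Put $J_1=[t_0,t_-]$, $J_2=[t_-,t_+]$ and $J_3=[t_+,t_1]$. The interval $J_1$ is damped. By Lemmas 2.1 and 2.2,
$$\mathcal K(J_1)+\mathcal K^*(J_2)+\mathcal K(J_3)=O(\sqrt\delta), \tag{2.7}$$
$$\mathcal K\ge L(t_-)K(t_-,t_+)R(t_+)\ge c\delta^2e^{ckd^2}. \tag{2.8}$$

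Finally, integrating $\dot\mu=-x$ and using (F1), we obtain $x(t_1)=-2+o(1)$ and
$$\mu(t_1)=\nu_n-\gamma+(n_0-n)\ell_--\Xi+o(1),\qquad0\le\Xi\le\ell+\ell_-. \tag{2.9}$$
Up to $o(1)$, $\Xi$ is the integral of $x-x_-(q)$ over $[nT,(n+1)T]$. Thus $\Xi=0$ for regular solutions, $\Xi=O(d)$ for falling ones, and $\Xi=\ell+\ell_-+O(d)$ for rising ones.

## 3 First and Second Variations Along the Canards

In this section, we prove the two estimates on which the theorems depend. Every variation $(\xi,\eta)$ of $(x,\mu)$ solves
$$\dot\xi=\eta-kf'(x)\xi+h,\qquad\dot\eta=-\xi .$$
Here $h=0$ for a variation of the initial point, and $h=1-\cos\lambda t$ for a variation of $B$. For a second variation, $h=-2kx\xi_1^2$, where $\xi_1$ is the first variation of $x$. Let $(A,\Gamma)$ solve the adjoint problem
$$\dot A=\Gamma,\qquad\dot\Gamma=kf'(x)\Gamma-A,\qquad A(t_1)=1,\quad\Gamma(t_1)=0. \tag{3.1}$$
Then $\frac d{dt}(A\eta-\Gamma\xi)=-\Gamma h$, and so
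$$\eta(t_1)=A(s)\eta(s)-\Gamma(s)\xi(s)-\int_s^{t_1}\Gamma h. \tag{3.2}$$

### 3.1 The First Variation

**Lemma 3.1.** *For every solution in the window,*
$$A(t_0)=1-\mathcal K+O(\sqrt\delta)(1+\mathcal K),\qquad\Gamma(t_0)=O(1+\mathcal K),$$
$$\int_J|\Gamma|(1-\cos\lambda t)\,dt=O(\sqrt\delta)(1+\mathcal K).$$
*For a critical solution, $\Gamma\ge R/2$ on $[t_-,t_1]$.*

**Proof.** From (3.1), $A(t)=1-\int_t^{t_1}\Gamma$ and $\Gamma=R-\mathcal T\Gamma$, where $\mathcal T$ is the positive Volterra operator
$$\mathcal Tu(s)=\int_s^{t_1}K(s,t)\int_t^{t_1}u(s')\,ds'\,dt .$$
For $s\in[t_0,t_0+T/4]$ we have $K(t_0,s)\le1$, so $R(t_0)\le T/4+R(s)$. Averaging over $s$ gives $R(t_0)=O(1+\mathcal K)$. For a regular solution, $\mathcal TR\le\mathcal KR$ gives $|\Gamma-R|\le2\mathcal KR$, and the claims follow.

Now let the solution be critical, so that $\mathcal K$ may be exponentially large. Put $R_1(s)=\int_s^{t_-}K(s,t)\,dt$ on $J_1$, and $R_1=0$ elsewhere. By (2.5), $R_1=O(\sqrt\delta)$. We split the integral
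$$\mathcal TR(s)=\iiint_{s<t<s'<t'}K(s,t)K(s',t')$$
into three parts.

- The part with $t\le t_-$ is at most $\mathcal KR_1(s)$.
- The part with $s'\ge t_+$ is at most $\mathcal K(J_3)R(s)$.
- In the remaining part, $t_-<t<s'<t_+$. The integrand equals $K(s,t')/K(t,s')$, so this part is at most $\mathcal K^*(J_2)R(s)$.

Also $\mathcal TR_1\le\mathcal K(J_1)R_1$. By (2.7) and induction, $\mathcal T^jR\le(C\sqrt\delta)^jR+j(C\sqrt\delta)^{j-1}\mathcal KR_1$. Summing the Neumann series, we find
$$|\Gamma-R|\le C\sqrt\delta\,R+2\mathcal KR_1. \tag{3.3}$$
This gives the statements about $A(t_0)$ and $\Gamma(t_0)$, and the lower bound for $\Gamma$.

It remains to bound $\int R\,(1-\cos\lambda s)\,ds$. Where $|s-t_-|\le\delta^{1/3}$, the weight is $O(\delta^{2/3})$. The interval $J_3$ contributes $O(\sqrt\delta)$. For all other $s$, the bound $R(t_-)\le Ck\mathcal K$ from (2.4) and Lemma 2.1 give
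$$R(s)\le R_1(s)+Ck\mathcal Ke^{-ck^{1/3}}.$$
These three bounds and (3.3) finish the proof. ∎

### 3.2 The Second Variation

Let the initial point range over a curve $x=\phi(\mu)$ with $\phi',\phi''=O(\sqrt\delta)$. Let $\Psi(\mu)$ be the resulting value of $\mu(t_1)$.

**Lemma 3.2.** *Fix $C_2$, and suppose that $\frac13\le\mathcal K\le C_2$. Then $ck^{1/3}\le\Psi''\le Ck$ if the solution is rising, and $ck^{1/3}\le-\Psi''\le Ck$ if it is falling.*

**Proof.** The solution is critical. We shift its critical grazing to $t=0$. By (2.8), $d\le\delta^{1/3}$.

Let $(\xi,\eta)$ be the variation with initial value $(\phi',1)$. Since $\mathcal K$ is bounded, Gronwall's inequality gives $|A|,|\eta|\le C$ and $|\Gamma|\le CR$. Variation of constants then gives $|\xi|\le C\sqrt\delta$ on $J_1$, and $|\xi|\le CL$ for $t\ge t_0+\sqrt\delta$. By (3.2),
$$\Psi''=-\Gamma(t_0)\phi''+\int_J2kx\xi^2\Gamma=\int_{t_-}^{t_1}2kx\xi^2\Gamma+O(1).$$
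By (2.4), $k\int L^2R\le k\mathcal K^2$, which proves the upper bounds. Lemma 3.1 also gives $\int_J\xi=\mathcal K+o(1)$. In each case below, we choose a time $t_2$ after which $\int k\xi^2\Gamma=O(1)$ and $\int|\xi|=o(1)$. It then follows that
$$\Psi''=\int_{t_-}^{t_2}2kx\xi^2\Gamma+O(1),\qquad\int_{t_-}^{t_2}\xi\ge\tfrac14. \tag{3.4}$$

**Step 1: rising solutions.** Take $t_2=t_++\delta^{1/3}$, and let $L_3(t)=\int_{t_+}^tK(s,t)\,ds$. We have $L(t_+)\le Ck$, $K(t_+,t_2)\le Ce^{-ck^{1/3}}$ and $L_3(t_2)\ge c\delta$. Hence $L\le2L_3$ after $t_2$. The two tails are therefore $O(k\mathcal K(J_3)^2)=O(1)$ and $O(\mathcal K(J_3))=o(1)$.

On $[t_-,t_2]$ we have $x\ge\frac12$, because $\dot x<0$ on the line $x=\frac12$ at these times. Also $\Gamma\ge R/2\ge c\delta$. By (3.4) and the Cauchy–Schwarz inequality,
$$\Psi''\ge c\int_{t_-}^{t_2}\xi^2-C\ge ck^{1/3}.$$

**Step 2: the time shift along a falling solution.** Now $x$ changes sign, so we use the variation of time at fixed $x$. Let $v=\dot x$ and $F=k\dot q-x$, so that $\dot v=-kf'v+F$. With $s_0=C_1\sqrt\delta$, we have $0<F\le Ck$ on $[s_0,T/4]$. By Lemma 2.2(c), $v<0$ on $[t_-,s_0]$. If $v$ vanished in $[s_0,t_+]$, it would remain nonnegative until $T/4$, which is impossible. So $v<0$ on $[t_-,t_+]$.

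While $-\frac32\le x\le-1$, we have $v\le-k$. Afterwards $\frac d{dt}|v|\le-k|v|$ as long as $v<0$. Let $t_2$ be the first time after $t_+$ with $v=-1$. Then
$$t_2-t_+=O(\delta\log k),\qquad x(t_2)\le-\tfrac32,\qquad\int_{t_+}^{t_2}\frac{dt}{|v|}=O(\delta).$$

Put $\tau=-\xi/v$. It satisfies $|v|\dot\tau=\eta+F\tau$. On $[t_-,s_0]$ we have $\tau=O(\sqrt\delta)$. Since $L(t_+)\le Ck$, we have $\tau(t_+)=O(1)$. Gronwall's inequality gives
$$|\tau|\le C\big(|\tau(t_+)|+\delta\big)\quad\text{on }[t_+,t_2]. \tag{3.5}$$
So $\xi(t_2)=O(1)$. After $t_2$, we have $\Gamma=O(\delta)$ and $|\xi|\le C(e^{-ck(t-t_2)}+\delta)$. Hence (3.4) holds.

**Step 3: a convexity identity.** Let $\Omega=v\tau^2=\xi^2/v$. Differentiating the equations for $v$ and $\xi$ yields
$$\ddot v+kf'\dot v+2kxv^2+v=k\ddot q,\qquad v\ddot\tau+(2\dot v+kf'v)\dot\tau+k\ddot q\,\tau=0 .$$
Substituting these into $\ddot\Omega$, we obtain
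$$2kx\xi^2=-\big(\ddot\Omega+kf'\dot\Omega+\Omega\big)-k\ddot q\,\tau^2-2|v|\dot\tau^2. \tag{3.6}$$
By (3.1), $\Gamma$ times the bracket is the derivative of $\Gamma\dot\Omega+A\Omega$.

Both boundary values of this expression are $O(1)$. At $t_-$ we have $f'=0$, $\dot\xi=\eta$, $\dot v=O(\sqrt k)$ and $\xi=O(\sqrt\delta)$. So $\dot\Omega=O(|\xi|)$ and $\Gamma\dot\Omega=O(RL)=O(1)$. At $t_2$ we have $\Omega=O(1)$, $\dot\Omega=O(k)$ and $\Gamma=O(\delta)$. Since $\ddot q>0$ and $\Gamma\ge R/2$ on $[t_-,t_2]$, it follows that
$$\Psi''\le C-\int_{s_0}^{t_+}R\,|v|\,\dot\tau^2 .$$

For $s_0\le s\le t\le t_2$, the inequality $F>0$ gives $|v(t)|\le K(s,t)|v(s)|$. Integrating in $t$, we find $R(s)|v(s)|\ge x(s)-x(t_2)\ge\frac12$ for $s\in[s_0,t_+]$.

Finally, (3.4) says that $\int\tau|v|\ge\frac14$, while $\int|v|\le5$. In view of (3.5), $|\tau|$ must reach a positive constant within $[s_0,t_+]$. It starts from $O(\sqrt\delta)$, and the interval has length at most $\delta^{1/3}$. By the Cauchy–Schwarz inequality, $\int_{s_0}^{t_+}\dot\tau^2\ge ck^{1/3}$. ∎

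## 4 The Slow Drift and the Reduction to a Circle Map

In this section, we join the window to the long motion along the attracting branch, and we describe the resulting half-cycle map.

### 4.1 The Drift

A solution is *drifting* while $x\ge x_+(m)$ and $\mu\ge1$. The first inequality persists as long as the second holds, because $m$ decreases and $\dot x\ge0$ at $x=x_+(m)$. During a drift,
$$-4\le\dot\mu\le-1,\qquad kf'(x)\ge\sqrt{2k\mu}.$$

**Lemma 4.1.**

1. *Each derivative of the flow along a drift, with respect to the initial point and $B$, is bounded by a power of $k$.*
2. *If two solutions drift during a common time interval of length at least $ck$ and end with the same $\mu$, then their final distance is negligible.*
3. *A drift from $m=2y_c+O(\delta)$ to $\mu=O(1)$ lasts $k(\mathcal N+o(1))$ periods. For a fixed duration, the final value $D(x,\mu,B)$ of $\mu$ satisfies*
$$D_\mu=\kappa+o(1),\qquad D_x=O(\delta),\qquad D_B-2D_\mu=-\ell\beta+o(1),$$
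*and its second derivatives in $(x,\mu)$ are $O(\sqrt\delta)$.*

**Proof.** We use (3.1) and (3.2) on the time interval $[t_0,t_1]$ of the drift. The ratio $r=\Gamma/A$ solves $\dot r=kf'r-1-r^2$. In backward time it cannot leave $[0,(k\mu)^{-1/2}]$. Hence
$$A(s)=\exp\Big(-\int_s^{t_1}r\Big),\qquad\int_s^{t_1}r\le2\sqrt{m(s)},\qquad0\le\Gamma\le(k\mu)^{-1/2}. \tag{4.1}$$
For a variation with bounded initial data and bounded $h$, it follows that
$$\eta=O(1),\qquad|\xi(t)|\le|\xi(t_0)|K(t_0,t)+C(k\mu)^{-1/2}. \tag{4.2}$$
So the linear propagator is bounded on every subinterval. Statement 1 follows by induction on the order, using variation of constants.

The difference of two solutions solves the homogeneous variational system with $f'$ replaced by a mean value $\bar f'$, and $k\bar f'\ge c\sqrt{k\mu}$. As above, $r=O((k\mu)^{-1/2})$. If $\eta(t_1)=0$, then (3.2) gives $\eta=r\xi$. So $\dot\xi=(r-k\bar f')\xi$, and statement 2 follows from $\int\sqrt{k\mu}\,dt\ge ck^2$.

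Where $m$ is bounded away from zero, and outside an initial layer, we have $x=x_+(m+q)+o(1)$ and $r=(1+o(1))/(kf'(x))$. Over one period, $m$ then drops by $\delta(M+o(1))$, while
$$\int r=\delta(M_m+o(1)),\qquad\int r\,(1-\cos\lambda t)=\delta(M_b+o(1)).$$
By (4.1), the range $m\le\epsilon$ contributes $O(\sqrt\epsilon)$ in total. Summing over periods gives the duration, the formula $A=\ell/M(m)+o(1)$, and
$$D_B=-\ell\int_0^{2y_c}M_bM^{-2}\,dm+o(1).$$
Since $\beta=2/\ell_-+\int_0^{2y_c}M_bM^{-2}\,dm$, the first derivatives are as stated. By (3.2), (4.1) and (4.2), the second derivatives are at most $C\delta+C\int k(k\mu)^{-3/2}\,dt=O(\sqrt\delta)$. ∎

### 4.2 The Annulus

On the section $t=-T/2$, put
$$\theta_0=n_1+\frac{\ell/2-\gamma-\mu}{\ell}.$$
We fix the integer $n_1$, and then the constant $\mu_1$ of Section 2.2, so that $|\theta_0|\le15$ implies $1\le\mu\le\mu_1$.

Apply $P^{\lfloor k/(4T)\rfloor}$ to a suitable segment of the line $x=3$. By (4.1), the image is a graph $x=\phi(\mu,B)$ over $|\theta_0|\le15$. The estimates (4.1) and (4.2) give $\phi_\mu,\phi_{\mu\mu},\phi_B=O(\sqrt\delta)$. They also show that $\theta_0\circ P-\theta_0-1$ is $o(1)$ along the graph, together with two derivatives in $\mu$ and one in $B$.

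By Lemma 4.1, every drift of duration at least $ck$ that ends on the section with $|\theta_0|\le15$ ends negligibly close to the graph. Each derivative of the maps below is $O(e^{Ck})$, by Lemma 4.1 for drifts and by Gronwall's inequality for windows. By interpolation, a function with such bounds that is negligible in $C^0$ is also negligible in $C^4$.

Let $w_0=x-\phi$. Take a smooth function $\psi\ge0$ supported in $(10,13)$ and positive on $[10.5,12.5]$. For a point near the graph with $|\theta_0|\le9$, put $\psi_j=\psi\circ\theta_0\circ P^j$ and
$$\theta=\frac{\sum_j\psi_j\,(\theta_0\circ P^j-j)}{\sum_j\psi_j},\qquad W=\sum_j\psi_j\,w_0\circ P^j .$$
The sums run from $j=0$ until $\theta_0\circ P^j$ first exceeds $13$. Then $\theta\circ P=\theta+1$ and $W\circ P=W$ exactly. Along the graph, $\theta-\theta_0=o(1)$ with the same derivatives as above, and $W$ is negligible. Also $\partial W/\partial w_0\ge e^{-Ck}$ there, because $\det DP^j\ge e^{-Ck}$.

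For small $c_*>0$, the functions $\theta$ and $w=e^{c_*k^2}W$ are therefore coordinates on a thin strip $|\theta|\le8$, $|w|\le1$. Identifying points under $P$ turns the strip into the annulus $\mathbb A=(\mathbb R/\mathbb Z)\times[-1,1]$.

The *half-cycle map* is $\mathcal G=Q^{2N+1}$. It consists of a window, the reflection (2.3), and a drift of $N-n_0$ periods. We choose $N=k(\mathcal N+o(1))$ so that the image of $|\theta|\le2$ lies in the strip. This is possible by (2.9) and Lemma 4.1. Since $\mathcal G$ commutes with $P$, it is an embedding of $\mathbb A$ into its interior, and
$$\mathcal G(\theta,w)=\big(G(\theta),0\big)+\text{a term negligible in }C^3\text{ with respect to }(\theta,w,B). \tag{4.3}$$
Here $G(\theta)$ is the first component of $\mathcal G(\theta,0)$, and $G(\theta+1)=G(\theta)+1$. Replacing $N$ by $N+1$ adds $1$ to $G$. A fixed point of $\mathcal G+(j,0)$ is a symmetric subharmonic of order $2(N+j)+1$.

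By Lemma A.1, every solution except one repelling harmonic eventually drifts, possibly after applying $Q$. It then passes through a window and a full drift, so its $Q$-orbit enters the strip. Thus $\mathcal G$ is a first return map for $Q$. The orbits through $\bigcap_j\mathcal G^j(\mathbb A)$ form an attractor whose basin is the plane minus the repelling fixed point.

### 4.3 The Circle Map

Define $\alpha(B)=G(\frac12)+\frac\kappa2$.

**Proposition 4.2.** *There are points $a_-<p_-<p_+<a_+$, all of size $o(1)$, such that the following hold.*

- **(G1)** *$G=\alpha-\kappa\theta+o(1)$ on $[p_+,1+p_-]$. On compact subsets of $(0,1)$, $G'=-\kappa+o(1)$. Everywhere, $G'\ge-\kappa-o(1)$.*
- **(G2)** *$G'>2$ on $(p_-,p_+)$ and $G'<-\kappa/2$ on $(a_+,1+a_-)$, with equality at the endpoints. Also $1\le G''\le Ck$ on $[a_-,p_-]$, and $1\le-G''\le Ck$ on $[p_+,a_+]$.*
- **(G3)** *For fixed $\epsilon>0$, let $S=[s_-,s_+]\subset[p_-,p_+]$ be the interval with $G(S)=[\alpha-1-\kappa+\epsilon,\alpha-\epsilon]$. Then $G'\ge e^{c_\epsilon k}$ on $S$.*
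- **(G4)** *$\partial_BG=\beta+o(1)(1+|G'|)$.*

**Proof.** We compose the window with (2.3) and Lemma 4.1.

First, the variation of $x(t_1)$ is harmless. On the last period of the window, $f'\ge c$. The mean value theorem applied to $\dot\eta=-\xi$ then gives $|\xi(t_1)|\le C\sup(|\eta|+\delta|h|)$, with the supremum over that period. The upper bounds of Section 3 hold equally with $t_1$ replaced by any time in the last two periods. Since $D_x=O(\delta)$, the variation of $x(t_1)$ contributes $O(\delta)(1+\mathcal K)$ to first derivatives. It contributes $O(1)$ to $G''$ when $\mathcal K$ is bounded.

Lemma 3.1 and the chain rule now give
$$G'=\kappa(\mathcal K-1)+o(1)(1+\mathcal K),\qquad\partial_BG=\beta+o(1)(1+\mathcal K). \tag{4.4}$$
For bounded $\mathcal K$, they also give $G''=(\kappa\ell+o(1))\Psi''+O(1)$. This proves (G4) and the lower bound for $G'$.

By (2.6), $\nu_j=\ell(n_1-j-\theta)+o(1)$. Lemma 2.2 holds for arbitrarily small fixed $\sigma$, so $\mathcal K=o(1)$ on compact subsets of $(0,1)$. There, (2.9) and (4.4) give the formulas in (G1).

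Fix a small $\sigma_1>0$ so that the solutions with $|\theta|\le\sigma_1$ are critical. For these, (2.9) gives
$$G=\begin{cases}\alpha-\kappa\theta+O(d)+o(1)&\text{if falling,}\\ \alpha-1-\kappa(1+\theta)+O(d)+o(1)&\text{if rising.}\end{cases} \tag{4.5}$$

On the set $Z=\{|\theta|\le\sigma_1:G'\le2\}$, the integral $\mathcal K$ is bounded, so $d=o(1)$ by (2.8). By (4.5) and continuity, each component of $Z$ is entirely rising or entirely falling. The component containing $-\sigma_1$ is rising, and the one containing $\sigma_1$ is falling.

Where $-\kappa/2\le G'\le2$, we have $\mathcal K\ge\frac13$, so Lemma 3.2 applies. On the first component, once $G'$ reaches $-\kappa/2$, it therefore increases to $2$. Any other component begins with $G'=2$ and $G''\le0$, so it is falling. On it, $G'$ decreases through $-\kappa/2$ and cannot return to that value. It therefore extends to $\sigma_1$.

So $Z$ has exactly two components, which proves (G2). Together with (4.5), this completes (G1). On $S$, (4.5) forces $d\ge c\epsilon$, and (G3) follows from (2.8) and (4.4). ∎

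Thus $G$ has exactly two critical points on the circle, a minimum $e_-\in(a_-,p_-)$ and a maximum $e_+\in(p_+,a_+)$. The phase $\alpha$ is a smooth function of $B$ modulo $1$, with $\alpha'=\beta+o(1)$. Its lift, regarded as a function of $b$, is the function $\alpha_k$ of Theorem 1.2.

## 5 Hyperbolicity Outside an Exponentially Small Set of Amplitudes

In this section, we prove Theorems 1.1 and 1.2. The range of $B$ is covered by $O(k)$ bounded intervals, on each of which $N$ is constant and $-\frac{1-\kappa}2\le\alpha\le\frac{1+\kappa}2$. On such an interval, $\kappa$ and $\beta$ vary by $o(1)$, and we freeze them.

Replacing $G(\theta)$ by $-G(-\theta)-1$ and $B$ by $-B$ preserves (G1)–(G4) and replaces $\alpha$ by $\kappa-\alpha$. So we may assume that
$$-\tfrac12(1-\kappa)\le\alpha\le\tfrac12\kappa .$$
Fix $\epsilon\le\kappa(1-\kappa)/20$ in (G3). Choose $\rho=e^{-ck}$ so that $G'\ge\rho^{-4}$ on $S$. Then $|S|\le2\rho^4$, and (G4) gives $ds_+/dB=o(1)$.

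### 5.1 The Stable Subharmonics

On $Y=[s_+,1+s_-]$, we have
$$|G-\alpha+\kappa\theta|\le\epsilon+o(1),\qquad\alpha-\kappa-o(1)\le G\le G(e_+)=\alpha+o(1).$$
Let $Y_2=[1+\alpha-\kappa-\epsilon,\,1+s_-]$. Since $(1-\kappa)(\kappa-\alpha)\ge10\epsilon$, the map $G+1$ sends $Y_2$ into $[1+\alpha-\kappa-\epsilon/2,\,1-7\epsilon]$. There $G'=-\kappa+o(1)$. By (4.3), $\mathcal G$ has a sink that attracts all of $Y_2\times[-1,1]$.

Let $u\in(p_+,e_+)$ be the point with $G'(u)=1$, and put
$$\zeta(B)=G(u)-u=\max_{[s_+,1/2]}(G-\theta).$$
By (G4), $\zeta'=\beta+o(1)$. Our *first exclusion* removes the parameters with $|\zeta|\le\rho$. They have measure $O(\rho)$.

Suppose that $\zeta>\rho$. Put $\bar u=\max(e_+,G(e_+))+\rho$ and $U=[u+\rho/2,\bar u]$. By (G1) and (G2), $|G'|\le1-\rho/2$ on $U$. The upper bound on $|G''|$ shows that $u-p_+$, $e_+-u$ and $G(e_+)-G(u)$ are all at least $c\delta$. Also $G\ge\min(e_+,G(e_+))-\rho$ on $[e_+,\bar u]$. Hence
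$$G\big([u-\rho/8,\bar u]\big)\subset[u+3\rho/4,\ \bar u-\rho].$$
So $\mathcal G$ has a second sink, which attracts all of $[u-\rho/8,\bar u]\times[-1,1]$. The two sinks correspond to $G+1$ and $G$, so their orders differ by $2$.

Call a forward orbit $(\theta_j,w_j)$ of $\mathcal G$ *free* if it does not converge to a sink constructed above. By (4.3), $\theta_{j+1}-G(\theta_j)$ is negligible modulo $1$. A free orbit avoids $Y_2$, and so
$$\theta_j\in Y\ \Longrightarrow\ \theta_{j+1}\in S\cup Y_1,\qquad Y_1:=[s_+,\,G(e_+)+\rho^2]. \tag{5.1}$$
No integer is added in this step, and $Y_1$ may be empty.

### 5.2 Expansion Along Free Orbits

**Lemma 5.1.** *Outside a set of $B$ of measure $O(\rho)$, there is $c_k>0$ such that every free orbit satisfies*
$$|G'(\theta_j)|\ge\rho\quad\text{for all }j,\qquad\prod_{j<n}|G'(\theta_j)|\ge c_k(1+\rho/8)^n\quad\text{for all }n. \tag{5.2}$$

**Proof.** By (G2), a point with $|G'|<\rho$ lies within $\rho$ of $e_+$ or of $1+e_-$. In the second case it lies in $Y_2$.

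**Step 1: the case $\zeta>\rho$.** The $\rho$-neighborhood of $e_+$ lies in $U$, which gives the first inequality. A free orbit meets $Y_1$ only to the left of $u-\rho/8$, where $G'\ge1+\rho/8$. By (5.1), each visit to $Y\setminus Y_1$ after time zero directly follows a visit to $S$. Such a pair of steps expands by at least $\rho^{-3}$. This proves (5.2).

**Step 2: the critical orbit when $\zeta<-\rho$.** Now $Y_1\subset[s_+,e_+)$, and each step in $Y_1$ moves to the left by at least $\rho/2$. So a free orbit in $Y$ reaches $S$ within $3/\rho$ steps.

Let $H_B$ equal $G$ on $[e_-,e_+]$, extended by constants to $\mathbb R$. It is $C^1$ in $(\theta,B)$ and nondecreasing in $\theta$. By (G4),
$$\partial_BH+\tfrac12\beta\,\partial_\theta H\ge\tfrac34\beta. \tag{5.3}$$
Define $v_1(B)=G(e_+)$ and $v_{n+1}=H_B(v_n)$. By induction, $v_n'\ge\frac34\beta$. So $v_n-s_+$ has at most one zero $B_n$ in a slightly enlarged parameter interval.

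Put $\vartheta=8\rho^2/\beta$. Our *second exclusion* removes the parameters with $\zeta<-\rho$ and $|B-B_n|\le\vartheta$ for some $n\le3/\rho$. They have measure $O(\rho)$.

Suppose that a free orbit starts at a point with $|G'|<\rho$. Then $|\theta_1-v_1|\le2\rho^2$. Also $|\theta_{j+1}-H_B(\theta_j)|\le2\rho^2$ until the first $n\le3/\rho$ with $\theta_n\in S$. Integrating (5.3) gives $H_{B+\vartheta}(\theta+4\rho^2)\ge H_B(\theta)+6\rho^2$. By induction on $j\le n$,
$$v_j(B-\vartheta)+4\rho^2\le\theta_j\le v_j(B+\vartheta)-4\rho^2 .$$
Since $\theta_n=s_+(B\pm\vartheta)+o(\rho^2)$, the function $v_n-s_+$ changes sign on $[B-\vartheta,B+\vartheta]$. So $B$ was excluded. This proves the first inequality.

**Step 3: the passage through $Y_1$ when $\zeta<-\rho$.** Let $\theta_1>\theta_2>\cdots$ be consecutive points of a free orbit in $Y_1$. Put $\Delta_j=\theta_j-G(\theta_j)\in[\rho,1]$. If $j\ge2$ and $\theta_j\ge u$, then concavity on $[u,e_+]$ gives
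$$G'(\theta_j)\ge\frac{G(\theta_{j-1})-G(\theta_j)}{\theta_{j-1}-\theta_j}\ge(1-\rho^2)\frac{\Delta_j}{\Delta_{j-1}} .$$
These factors telescope to a product of at least $\rho/2$. The later factors, with $\theta_j<u$, exceed $1$.

Including $\theta_1$ and the point before it, any stay in $Y$ has derivative at least $\rho^3/2$ in modulus. It lasts at most $3/\rho$ steps and is followed by a factor of at least $\rho^{-4}$. This proves (5.2). ∎

### 5.3 Proof of Theorem 1.1

Let $E_k$ be the set of excluded values of $b=B/k$. There are $O(k)$ parameter intervals, so $|E_k|=O(\rho)$. Fix $b\notin E_k$.

Let $\Lambda$ be the set of points of $\bigcap_j\mathcal G^j(\mathbb A)$ whose orbits are free. It is compact and invariant. By (4.3) and (5.2), $D\mathcal G$ maps the cone $|dw|\le|d\theta|$ strictly into itself along free orbits. It stretches the $\theta$-component of such vectors by at least $(1-\rho^2)|G'|$, and hence exponentially along orbits. Since $\det D\mathcal G$ is negligible, the cone criterion shows that $\Lambda$ is a hyperbolic set of saddle type. The return times are bounded, so the corresponding invariant set of $P$ is also hyperbolic.

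By Section 4.2, the chain recurrent set of $P$ lies in the union of this set, the sinks and the repelling fixed point. A diffeomorphism with a hyperbolic chain recurrent set satisfies Axiom A [FS77].

A point on both a stable and an unstable manifold of saddle type lies in the attractor and has a free orbit. It therefore belongs to the hyperbolic set, and the intersection is transverse. This proves statement 1. Statement 2 follows from Section 5.1, since $\Lambda$ contains no stable periodic orbit.

For a $C^2$ Axiom A diffeomorphism, the stable set of a basic set has measure zero unless the basic set is an attractor [Bo75, Theorem 4.11]. An attractor inside $\Lambda$ would contain an unstable arc. The images of this arc would stay tangent to the cone and grow until they met $Y_2\times[-1,1]$. That is impossible for free orbits, which proves statement 3. ∎

### 5.4 Proof of Theorem 1.2

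Take $\epsilon$ small compared with $(1-\kappa)\epsilon_1$. By the symmetry above, it suffices to treat $\alpha\le-\epsilon_1$ and $\alpha\ge\epsilon_1$. Note that $\zeta=\alpha+o(1)$.

If $\alpha\le-\epsilon_1$, then $G+1$ maps $Y$ into $Y_2$. So free orbits stay in $S$, and (5.2) holds with no exclusion. Among the integer translates of $S$, the interval $G(S)$ covers $S-1$ and meets no other. Hence $\Lambda$ is a single saddle fixed point.

If $\alpha\ge\epsilon_1$, then Step 1 of Lemma 5.1 applies with no exclusion, and $G$ maps $Y_1$ into $U$. So free orbits visit only $S$ and
$$S'=Y\cap G^{-1}\big([s_--\rho,\,s_++\rho]\big).$$
The set $S'$ is a short interval near $\alpha/\kappa$, on which $G$ is monotone. Among the translates of $S$ and $S'$, the interval $G(S)$ covers $S$, $S-1$ and $S'-1$ and meets no other. The interval $G(S')$ covers $S$ and meets no other.

The margins are not negligible, so the rectangles over $S$ and $S'$ are mapped fully across one another in the same pattern. Together with the cone estimates, this conjugates $\mathcal G|_\Lambda$ to the stated edge shift.

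In both cases, global hyperbolicity follows as in Section 5.3. The last claim of the theorem follows from $\alpha_k'=k(\beta+o(1))$ by letting $\epsilon_1\to0$. ∎

## 6 Strange Attractors Inside the Exceptional Set

In this section, we prove Theorem 1.3. We rescale a return near $e_+$ to the quadratic family, as is done near homoclinic tangencies [PT93, MV93]. We then use Berger's form of the Benedicks–Carleson theorem [BC91].

**Theorem 6.1 ([Be19, Main Theorem]).** *There are $\epsilon_*,m_*>0$ with the following property. If $\mathcal E(X,w,a)$ has $C^2$ norm less than $\epsilon_*$, then the map $(X,w)\mapsto(X^2+a,0)+\mathcal E$ has a physical SRB measure for a set of $a$ near $-2$ of Lebesgue measure at least $m_*$.*

**Proof of Theorem 1.3.** For $|\alpha|\le\epsilon$, the image of $S$ under $G+1$ contains $[-\epsilon,\epsilon]$. So we can define $z_0=e_+$ and $z_i\in S$ by $G(z_i)+1=z_{i-1}$.

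Fix an integer $n$, to be chosen independently of $k$. The continuous function $G(e_+)-z_n=\alpha+o(1)$ vanishes at some $B_*$. At $B=B_*$, put
$$\Pi_i=\prod_{j=1}^iG'(z_j),\qquad\Sigma=\tfrac12\Pi_nG''(e_+).$$
Then $\frac12\rho^{-4n}\le\frac12\Pi_n\le|\Sigma|\le e^{C_nk}$. Keeping the points $z_i$ at their positions for $B=B_*$, we introduce
$$X_i=\Sigma\,\Pi_i\,(\theta-z_i),\qquad a=\Sigma\,\Pi_n\,\beta\,(B-B_*).$$

We have $\|G\|_{C^3}\le e^{Ck}$ in $(\theta,B)$, with $C$ independent of $n$. By (G4), $\partial_BG=\beta+o(1)$ at $e_+$, and $\partial_BG=o(G')$ on $S$. By Taylor's formula, the successive steps from $z_0$ through $z_n,\dots,z_1$ and back to $z_0$ take the form
$$X_n=X_0^2+(1+o(1))\,a+O(e^{Ck}/|\Sigma|),\qquad X_{i-1}=X_i+o(1)\,a+O(e^{Ck}/|\Sigma|).$$
The errors are measured in $C^2$ on bounded sets. We fix $n$ so large that $e^{Ck}\rho^{4n}\to0$.

These rescalings magnify the error in (4.3) by at most $e^{C_nk}$, so it remains negligible. In the coordinates $(X_0,4w)$, the map $\mathcal G^{n+1}$ is therefore $(X_0^2+a,0)+o(1)$ in $C^2([-4,4]^3)$.

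We cut off the error outside $[-3,3]^3$ and apply Theorem 6.1. Invariant probability measures of the resulting map are supported where the cutoff has no effect. So $\mathcal G^{n+1}$ has an SRB measure for a set of $b$ of measure at least
$$\frac{m_*}{k\beta\,\Pi_n|\Sigma|}\ge e^{-Ck}.$$

The return is a fixed power of $Q$. Averaging over the intermediate iterates and taking an ergodic component gives an SRB measure for $P$, with one positive and one negative exponent. Such a measure is physical [PS89]. A set of solutions of positive measure then fails to converge to a periodic solution, so these values of $b$ belong to $E_k$. ∎

## 7 Conclusions and Discussion

We have shown that the Cartwright–Littlewood equation is hyperbolic and structurally stable, with one or two stable subharmonics, for all amplitudes outside a set whose measure lies between $e^{-Ck}$ and $e^{-ck}$. A horseshoe coexists with two stable subharmonics for a proportion $\kappa(b)$ of the amplitudes. Observable chaos also occurs, but it is exponentially rare.

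Formula (4.4) explains this contrast. The integral $\mathcal K$ is positive, so the slope of the half-cycle map never reaches $-1$. A stable subharmonic that closes up after one cycle therefore cannot undergo period doubling. It can only merge with a saddle. After it has done so, the critical orbit escapes to the other sink, unless it lands exponentially close to the maximal canard.

Several questions remain. We have not matched the two exponents, and we have not classified the dynamics for $b\in E_k$. Our estimates are not uniform as $b$ approaches $0$ or $\frac23$, or as $\lambda$ approaches $0$ or $\infty$. The last two limits lead towards the low- and high-frequency regimes of [BDG16]. It would be of interest to follow the hyperbolic dynamics found here into both.

## Appendix A: Proof That All Solutions but One Reach an Attracting Branch

In this appendix, we justify the global statements used in Sections 2.1 and 4.2.

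**Lemma A.1.** *The map $P$ has an absorbing disc, and every solution eventually satisfies $|x|\le4$ and $|y|\le10$. There is a hyperbolic repelling solution of period $T$. Every other solution, or its symmetric image, is drifting with $m\ge y_c/4$ at some later time.*

**Proof.** Let $\mathcal L_\pm=\pm y+\frac12\delta^2(3\mp x)_+^2$. Then
$$\dot{\mathcal L}_+=-\delta\big[x+(3-x)_+(y-b\cos\lambda t-f(x))\big].$$
Suppose that $\mathcal L_+\ge10$ and $x\le3$. Either $y\ge8$ and $f(x)\le6$, or $x<3-2k$ and the cubic term dominates. In both cases $y-b\cos\lambda t-f(x)\ge1$. So $\dot{\mathcal L}_+\le-3\delta$ whenever $\mathcal L_+\ge10$, and likewise for $\mathcal L_-$.

The compact convex set $\{\max\mathcal L_\pm\le10\}$ is therefore absorbing, and $P$ maps it into its interior. In it $|y|\le10$, so $|x|$ decreases until $|x|\le4$. From now on we consider only times after this has happened.

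Call a solution *captured* if at some time $x\ge1$ and $y\ge-y_c/2$, or $x\le-1$ and $y\le y_c/2$. In the first case, $\dot x\ge kq$ while $1\le x\le x_+(m)$. So the solution is drifting within one period. The second case is symmetric.

Consider a solution that is never captured, and suppose that $y\le-y_c/4$ at some time. It cannot reach $x=-1$ during the next two periods. So (F2) gives $x\ge x_0(m+q)-o(1)$ during the next period. By (2.2), $y$ drops by at least $c\delta$. This repeats indefinitely, contradicting $|y|\le10$.

By symmetry, $|y|<y_c/4$ at all times. Then (F2) and its mirror image give $x=x_0(m+q)+o(1)$, so that $-1\le f'(x)\le-c$.

A variation along such a solution, or the difference of two such solutions, satisfies $\ddot\eta-p(t)\dot\eta+\eta=0$ with $ck\le p\le k$. For this equation, the positive definite form $\dot\eta^2+\eta^2-\delta\eta\dot\eta$ grows exponentially. Hence at most one solution is never captured.

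By Brouwer's theorem, $P$ has a fixed point. The corresponding solution is not captured, since $y$ is strictly monotone over many periods during a drift. The same quadratic form shows that it is a hyperbolic source. ∎
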